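# Sharp higher-order Cheeger inequalities for all graph $p$-Laplacians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h_k$ be the $k$-way Cheeger constant of a signed graph, and let $\lambda_{k,p}$ be the $k$-th min-max eigenvalue of its normalized $p$-Laplacian. We determine, for every $1\le p<\infty$, the order in $k$ of the best constant in $h_k\le C_p(k)\,\lambda_{k,p}^{1/p}$. It is $\log k$ for $p=1$ and $\sqrt{\log k}$ for every $p>1$. This covers both the ordinary and the dual Cheeger constants. The case $p=1$ proves a conjecture of D. Zhang, with the conjectured factor $k^2$ replaced by the optimal $\log k$. For $p=2$ we prove the optimal form of Miclo's conjecture: there are $k$ disjointly supported functions with Rayleigh quotients $O(\lambda_{k,2}\log k)$.

## 1. Introduction

### Setting

Let $(V,E)$ be a finite loopless graph with edge weights $w_e>0$, signs $\sigma_e\in\{\pm1\}$ and vertex weights $\mu_x>0$. Put $d_x=\sum_y w_{xy}$. The graph is *normalized* if $\mu=d$. For $e=xy$ let $\nabla_e f=f_x-\sigma_e f_y$, and set
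$$\mathcal E_p(f)=\sum_e w_e|\nabla_e f|^p,\qquad \|f\|_p^p=\sum_x\mu_x|f_x|^p,\qquad R_p(f)=\frac{\mathcal E_p(f)}{\|f\|_p^p}.$$

The *genus* of a compact symmetric set $A\subset\mathbb R^V\setminus\{0\}$ is the least $m$ for which there is an odd continuous map $A\to S^{m-1}$. Define
$$\lambda_{k,p}=\inf_{\operatorname{genus}A\ge k}\ \max_{f\in A}R_p(f),\qquad \Lambda_{k,p}=\min_{f_1,\dots,f_k}\ \max_i R_p(f_i),$$
where the $f_i$ are nonzero and have disjoint supports. The $\lambda_{k,p}$ are the variational eigenvalues of the $p$-Laplacian. For $p=2$ they are the usual eigenvalues.

The *$k$-way Cheeger constant* $h_k$ is defined like $\Lambda_{k,1}$, with the $f_i$ required to be *ternary*, that is, $\{0,\pm1\}$-valued. There are two main cases.

- If $\sigma\equiv1$, then $h_k$ is the usual $k$-way expansion, the minimum of $\max_i w(S_i,S_i^c)/\mu(S_i)$ over disjoint nonempty sets $S_1,\dots,S_k$.
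- If $\sigma\equiv-1$ and $\mu=d$, then $1-h_k$ is Liu's $k$-way dual Cheeger constant $h_k^+$ [Liu]. Also $\lambda_{k,1}$ is the eigenvalue $c_k^+$ of the signless 1-Laplacian of Shao, Yang and Zhang [SYZ].

In all results below, $2\le k\le|V|$. The letters $c,C$ denote positive absolute constants.

### Previous results

**The linear case.** For normalized unsigned graphs, Lee, Oveis Gharan and Trevisan [LOT] proved a conjecture of Miclo [Mic] in the form
$$\Lambda_{k,2}\le Ck^6\lambda_{k,2},\qquad h_k\le Ck^2\sqrt{\lambda_{k,2}}.$$
They, and Louis, Raghavendra, Tetali and Vempala [LRTV], obtained the factor $\sqrt{\log k}$ for $ck$ sets.

For exactly $k$ sets, Li obtained a polylogarithmic factor by a method that also gives disjointly supported functions, and Lau obtained $(\log k)^{3/2}$; see the account in [Li]. Li [Li] then proved the sharp bound $h_k\le C\sqrt{\lambda_{k,2}\log k}$. For the dual and signed constants, the factor $Ck^3$ is due to Liu [Liu] and to Atay and Liu [AL].

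**The nonlinear case.** The interest of the 1-Laplacian is that it removes the square root. One has $h_2=\lambda_{2,1}$ for unsigned graphs [HB, Ch], and $1-h_1^+=c_1^+$ [SYZ]. Shao, Yang and Zhang propose extending their theory to the multiway dual constants.

For general $k$, the inequalities of [CSZ, TH, GLZ] bound $h_m$, where $m$ is the number of nodal domains of a $k$-th eigenfunction. This number can be much smaller than $k$.

Zhang [Z] transferred the linear inequality to all $p$ by monotonicity in $p$. Combined with [Li], this settles the unsigned case for $p\ge2$. For $p<2$ it gives only $h_k\le C\sqrt{\lambda_{k,p}\log k}$, with exponent $1/2$ instead of $1/p$. Zhang conjectured that $h_k$ is at most $Ck^2$ times the $k$-th min-max eigenvalue of the 1-Laplacian [Z, Remark 1.2].

### New results

**Theorem A.** For every signed graph,
$$\lambda_{k,1}\le h_k\le\big(24\lceil\log_2k\rceil+2\big)\,\lambda_{k,1}.$$

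**Theorem B.** For every signed graph and $1<p\le2$,
$$\Lambda_{k,p}\le\frac{C}{p-1}(\log k)^{p/2}\,\lambda_{k,p}.\tag{1}$$
For every normalized signed graph and $1<p<\infty$,
$$h_k\le \frac{Cp^2}{p-1}\sqrt{\log k}\;\lambda_{k,p}^{1/p}.\tag{2}$$

**Theorem C.** For every $p\ge1$ and $k\ge500$ there is a normalized bipartite weighted graph such that, for both $\sigma\equiv1$ and $\sigma\equiv-1$, we have $h_k>0$ and
$$h_k\ge c\log k\cdot\lambda_{k,1}\quad\text{if }p=1,\qquad\quad h_k\ge c_p\sqrt{\log k}\;\lambda_{k,p}^{1/p}\quad\text{if }p>1.$$
Hence the dependence on $k$ in Theorem A, in (1) and in (2) is optimal.

Two parts of these statements are essentially known: the unsigned case of (2) for $p\ge2$, and the example for $p>1$, which is the standard noisy cube. Inequality (1) strengthens Li's theorem already for unsigned graphs and $p=2$. The example for $p=1$ is a new construction. It shows that the 1-Laplacian behaves differently from every other $p$-Laplacian.

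The Yang index, which is used in Zhang's conjecture, gives min-max values at least as large as the genus does. The same is true if one uses odd images of spheres. Our examples use odd images of spheres, so the theorems hold for all three definitions.

For the dual Cheeger constants, write $\lambda_1\le\dots\le\lambda_n$ for the normalized Laplacian spectrum. We obtain
$$c_k^+\le1-h_k^+\le C\log k\cdot c_k^+,\qquad 1-h_k^+\le C\sqrt{(2-\lambda_{n-k+1})\log k},$$
and both upper bounds are optimal in order. We do not claim that the dependence on $p$ in Theorem B is optimal.

## 2. Standard facts

An edge meets at most two of a family of disjoint supports. Taking the span of $f_1,\dots,f_k$ therefore gives $\lambda_{k,p}\le2^{p-1}\Lambda_{k,p}$. In particular, $\lambda_{k,1}\le h_k$.

For $s_t=\operatorname{sgn}(f)1_{\{|f|>t\}}$ we have
$$\mathcal E_1(f)=\int_0^\infty\mathcal E_1(s_t)\,dt,\qquad \|f\|_1=\int_0^\infty\|s_t\|_1\,dt.\tag{3}$$
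Hence $h_k=\Lambda_{k,1}$.

Write $f^{\langle r\rangle}=\operatorname{sgn}(f)|f|^r$. For $r\ge1$, the mean value theorem gives
$$|\nabla_e f^{\langle r\rangle}|\le r\max(|f_x|,|f_y|)^{r-1}|\nabla_e f|.\tag{4}$$
If $\mu=d$ and $1\le q\le p$, then (4) and Hölder's inequality give $qR_q(f^{\langle p/q\rangle})^{1/q}\le pR_p(f)^{1/p}$. So, as in [Z], normalized graphs satisfy
$$h_k\le p\,\Lambda_{k,p}^{1/p}\quad(p\ge1),\qquad\quad 2\lambda_{k,2}^{1/2}\le p\,\lambda_{k,p}^{1/p}\quad(p\ge2).\tag{5}$$
Thus (1) implies (2), and the optimality of (2) implies that of (1).

## 3. Proof of Theorem A

We use sets that minimize expansion among their subsets. This device appears in Oveis Gharan and Trevisan [OT] and in Lau's "cores" (see [Li]).

Assume $h:=h_k>0$. Put $b=\lceil\log_2k\rceil$ and $a=h/(4b)$.

Let $s\neq0$ be ternary with support $P$. For $A\subset P$, let $\partial_s(A)$ be the total weight of the edges $e$ between $A$ and $P\setminus A$ with $\nabla_es=0$. Checking each edge gives
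$$\mathcal E_1(s1_A)+\mathcal E_1(s1_{P\setminus A})=\mathcal E_1(s)+2\partial_s(A).$$
Call $s$ *minimal* if $R_1(s1_A)\ge R_1(s)$ for all nonempty $A\subset P$. Every nonzero ternary vector has a minimal restriction whose quotient is no larger. If $s$ is minimal, the identity gives
$$\mathcal E_1(s1_A)\le R_1(s)\mu(A)+2\partial_s(A)\qquad(A\subset P).\tag{6}$$
Call $s$ a *cluster* if it is minimal, $R_1(s)<h$, and
$$\partial_s(A)\ge a\min\{\mu(A),\mu(P\setminus A)\}\qquad(A\subset P).\tag{7}$$

Choose a maximal family of clusters $s_1,\dots,s_m$ with disjoint supports $P_1,\dots,P_m$. By the definition of $h$, we have $m\le k-1$. Let $U=V\setminus\bigcup_iP_i$.

**Step 1. Every $f$ supported in $U$ satisfies $\mathcal E_1(f)\ge\frac h2\|f\|_1$.**

Otherwise, by (3), $U$ supports a minimal $s$ with $R_1(s)<h/2$. It is not a cluster, so (7) fails for some $A$. By (6), both $s1_A$ and $s1_{P\setminus A}$ have quotient less than $R_1(s)+2a$. Replace them by minimal restrictions and repeat. After $b$ rounds we have $2^b\ge k$ disjointly supported ternary vectors with quotients less than $h/2+2ab=h$. This is a contradiction.

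**Step 2. A Poincaré inequality in codimension $m$.**

Suppose $\sum_x\mu_xs_i(x)f_x=0$ for every $i$. Let $I_i$ be the contribution to $\mathcal E_1(f)$ of the edges inside $P_i$ with $\nabla_es_i=0$.

On these edges $|\nabla_ef|=|g_x-g_y|$, where $g=s_if$. The function $g$ has mean zero on $P_i$. Let $\bar g$ be a median of $g$ on $P_i$. Integrating (7) over the level sets of $g$ gives
$$I_i\ge a\|(g-\bar g)1_{P_i}\|_1\ge\tfrac a2\|f1_{P_i}\|_1.$$
Hence $\|f1_{U^c}\|_1\le\frac2a\mathcal E_1(f)$.

For $A\subset P_i$ we have $\mathcal E_1(s_i1_A)\ge w(A,P_i^c)+\partial_{s_i}(A)$. So (6) gives $w(A,P_i^c)\le h\mu(A)+\partial_{s_i}(A)$. Integrating over the level sets of $|f|$,
$$\sum_{x\in P_i,\ y\notin P_i}w_{xy}|f_x|\le h\|f1_{P_i}\|_1+I_i.$$
On an edge from $x\in P_i$ to $y\in U$ we have $|f_y|\le|\nabla_ef|+|f_x|$. Together with Step 1, this yields
$$\tfrac h2\|f1_U\|_1\le\mathcal E_1(f1_U)\le\mathcal E_1(f)-\sum_iI_i+\sum_i\big(h\|f1_{P_i}\|_1+I_i\big)=\mathcal E_1(f)+h\|f1_{U^c}\|_1.$$
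Therefore
$$\|f\|_1\le\Big(\frac2h+\frac6a\Big)\mathcal E_1(f)=\frac{24b+2}{h}\,\mathcal E_1(f).$$

A set of genus at least $k$ contains a common zero of any $k-1$ linear functionals. Hence $\lambda_{k,1}\ge h/(24b+2)$. ∎

## 4. Sharp localization of quadratic forms

In this section, for given weights $c_e>0$, $W_x\ge0$ and $m_x>0$, write
$$\mathcal E(f)=\sum_ec_e(\nabla_ef)^2,\qquad W(f)=\sum_xW_xf_x^2,\qquad Q=\mathcal E+W,\qquad\|f\|^2=\sum_xm_xf_x^2.$$
Here and in Section 5, put $T=\sqrt{\log2k}\ge1$.

**Proposition 1.** Let $\tau>0$, and suppose that
$$T^2\mathcal E(f)+W(f)\le\tau\|f\|^2\tag{8}$$
on a $k$-dimensional space $\mathcal F$. Then there are $k$ nonzero functions with disjoint supports and $Q(f_i)\le C\tau\|f_i\|^2$.

Taking $W=0$ proves (1) for $p=2$. For $p<2$ it will be essential that the potential $W$ loses no logarithm.

### 4.1. A constant fraction of the functions

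We first use Gaussian threshold rounding, in the spirit of [LRTV, LOT].

**Lemma 2.** Allow $m_x\ge0$. Suppose that $\|\cdot\|$ is a norm on a space of dimension $r$, where $1\le r\le k$, and that (8) holds there. Then there are at least $c_0r$ disjointly supported functions with $Q(f_i)<C_0\tau\|f_i\|^2$. Here $0<c_0<1<C_0$ are absolute constants.

*Proof.* An orthonormal basis gives a map $F:V\to\mathbb R^r$ with
$$\sum_xm_xF_xF_x^{\mathsf T}=I,\qquad T^2\mathcal E(F)+W(F)\le\tau r,$$
where the forms are summed over coordinates. Write $F_x=|F_x|a_x$ with $|a_x|=1$, and put $\nu_x=m_x|F_x|^2$. Then $\nu(V)=r$. For each unit vector $a$ we have $\sum_y\nu_y\langle a,a_y\rangle^2=1$, so
$$\nu\{y:|\langle a,a_y\rangle|>1/2\}\le4.\tag{9}$$

Let $\xi$ be a standard normal variable. Put $t=\sqrt6\,T$, $q=\mathbb P(|\xi|>t)$ and $n=\lfloor1/(2q)\rfloor$. Then $1/4\le nq\le1/2$. Standard tail estimates give
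$$\mathbb P(|\xi|>t+1/t)\ge cq,\qquad\mathbb P(|\xi|>2t/\sqrt3)\le qe^{-t^2/6}=q/(2k).$$
Let $\eta$ be the odd function that is $0$ on $[0,t]$, is $1$ on $[t+1/t,\infty)$, and is linear in between. Define $D:\mathbb R^n\to\mathbb R^n$ by
$$D(z)_i=\operatorname{sgn}(z_i)\big(|z_i|-\max_{j\ne i}|z_j|\big)_+ .$$
This map is odd, and $D(z)$ has at most one nonzero coordinate. It is $\sqrt2$-Lipschitz, since it is continuous and its linear pieces are $0$ or $z\mapsto(z_i\pm z_j)e_i$.

Take independent standard Gaussian vectors $g_1,\dots,g_n\in\mathbb R^r$, and set
$$\psi(a)=D\big((\eta(\langle g_i,a\rangle))_{i\le n}\big),\qquad f_i(x)=|F_x|\,\psi_i(a_x).$$
The $f_i$ have disjoint supports, and $|\psi|\le1$. We estimate three expectations.

*Mass.* We have $\mathbb E|\psi(a)|^2\ge ncq(1-q)^{n-1}\ge c_1$ for an absolute $c_1>0$. So $\mathbb E\sum_i\|f_i\|^2\ge c_1r$.

*Squared mass.* Always $\mathbb E[\psi_i(a)^2\psi_i(b)^2]\le q$. If $|\langle a,b\rangle|\le1/2$, the bound improves to $q/k$. Indeed, the product vanishes unless $|\langle g_i,a\pm b\rangle|>2t$ for one choice of sign, and $|a\pm b|^2\le3$. By (9),
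$$\mathbb E\sum_i\|f_i\|^4\le nr(4q+rq/k)\le3r.$$

*Energy.* Expand $\eta$ in Hermite polynomials and use $1-\rho^j\le j(1-\rho)$ for $|\rho|\le1$. For unit vectors $a,b$ this gives
$$\mathbb E\big(\eta(\langle g_i,a\rangle)-\eta(\langle g_i,b\rangle)\big)^2\le|a-b|^2\,\mathbb E\,\eta'(\xi)^2\le t^2q|a-b|^2.$$
Thus $\mathbb E|\psi(a)-\psi(b)|^2\le t^2|a-b|^2$. Since $\psi$ is odd, on an edge with $|F_x|\ge|F_y|$ we get
$$\mathbb E\sum_i(\nabla_ef_i)^2\le2(|F_x|-|F_y|)^2+2t^2|F_y|^2|a_x-\sigma_ea_y|^2\le2t^2|\nabla_eF|^2.$$
Also $\sum_iW(f_i)\le W(F)$. Hence $\mathbb E\sum_iQ(f_i)\le12\tau r$.

Now put $\varepsilon=c_1/30$ and
$$Z_i=\|f_i\|^2-\varepsilon\|f_i\|^4-\varepsilon Q(f_i)/\tau.$$
Then $Z_i\le1/(4\varepsilon)$ and $\mathbb E\sum_iZ_i\ge c_1r/2$. In some outcome, at least $2\varepsilon c_1r$ of the $Z_i$ are positive. The corresponding $f_i$ are as required. ∎

### 4.2. Splitting and cutoffs

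For $P\subset V$, let $\lambda_j(P)$ be the $j$-th eigenvalue of $Q$ on the functions supported in $P$. Set $\lambda_j(P)=\infty$ if $|P|<j$.

**Lemma 3.** If $\lambda_2(P)\le s$, then $P$ contains disjoint sets $P_1,P_2$ with $\lambda_1(P_i)\le64s$.

*Proof.* Take an orthonormal basis $f_1,f_2$ of the span of the first two eigenfunctions. Pointwise,
$$|f_1^2-f_2^2|+|2f_1f_2|\ge f_1^2+f_2^2.$$
After rotating the basis by $\pi/4$ if necessary, we may therefore assume that $\sum m|f_1^2-f_2^2|\ge1$. Since $\sum m(f_1^2-f_2^2)=0$, the positive and negative parts each have sum at least $1/2$.

Put $(v_1,v_2)=D(f_1,f_2)$, with $D$ as above for $n=2$. By Cauchy–Schwarz,
$$\tfrac12\le\|v_i\|\,\big\||f_1|+|f_2|\big\|\le2\|v_i\|.$$
Also $Q(v_i)\le2Q(f_1)+2Q(f_2)\le4s$. Take $P_i=\operatorname{supp}v_i$. ∎

Let $(\Delta\chi)_x=m_x^{-1}\sum_yc_{xy}(\chi_x-\chi_y)$ be the *unsigned* Laplacian. Expanding the square on each edge gives
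$$\mathcal E(\chi g)=\sum_{e=xy}c_e\chi_x\chi_y(\nabla_eg)^2+\sum_xm_xg_x^2\,\chi_x(\Delta\chi)_x.\tag{10}$$

**Lemma 4.** Let $M>0$ and $\lambda_1(P)\le M/2$. There is a function $\chi$ with
$$0\le\chi\le1_P,\qquad\Delta\chi\le M\chi,\qquad\lambda_1(\{\chi>1/2\})\le2M.$$

*Proof.* Passing to a component, assume that $P$ is connected. The functions satisfying the first two conditions form a compact set that is closed under pointwise maxima. Let $\chi$ be its largest element.

The first Dirichlet eigenfunction of $\Delta$ on $P$ is positive on $P$, and its eigenvalue is at most $\lambda_1(P)$. A multiple of it is admissible, so $\chi>0$ on $P$.

If $x\in P$ and $\chi_x<1$, then $(\Delta\chi)_x=M\chi_x$, since otherwise we could increase $\chi_x$. If $\chi_x=1$, then $(\Delta\chi)_x\ge0$. So $\Delta\chi\ge0$ on $P$.

Let $u$ attain $\lambda_1(P)$, and write $u=\chi g$. By (10),
$$M\|u1_{\{\chi<1\}}\|^2\le Q(u)\le\tfrac M2\|u\|^2.$$
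Put $\eta=(2\chi-1)_+\le\chi$. Then $\eta g=u$ on $\{\chi=1\}$, so $\|\eta g\|^2\ge\frac12\|u\|^2$.

Where $\eta>0$ we have $\Delta\eta\le2\Delta\chi$. Hence $\eta\Delta\eta\le2\chi\Delta\chi$ everywhere. By (10),
$$Q(\eta g)\le2Q(u)\le2M\|\eta g\|^2.$$
Since $\eta g$ is supported in $\{\chi>1/2\}$, this proves the lemma. ∎

### 4.3. Proof of Proposition 1

We set aside the sets that cannot be split, at the cost of one dimension each. All other sets split often enough to make up for the factor $c_0$. A count based on the first two local eigenvalues also appears in [Li].

Put $b=\lceil\log_2(1/c_0)\rceil$ and $s_j=256^j\cdot500C_0\tau$. Call $P$ *rigid* if, for some $0\le j<b$,
$$\lambda_1(P)\le s_j\quad\text{and}\quad\lambda_2(P)\ge4s_j.$$

Given $\chi_1,\dots,\chi_{i-1}$, choose a rigid set $P_i\subset\{\sum_{l<i}\chi_l^2<1/4\}$ if there is one. Let $M_i=2s_j$ for the corresponding $j$, and let $\chi_i$ be given by Lemma 4 with $M=M_i$.

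The sets $A_i=\{\chi_i>1/2\}$ are nonempty and disjoint, and $\lambda_1(A_i)\le s_b$. So the process stops, say after $r$ steps. If $r\ge k$, we are done. Assume $r<k$, and put
$$\rho=\Big(\sum_i\chi_i^2\Big)^{1/2},\qquad\zeta=(1-2\rho)_+ .$$
Considering the last $\chi_i$ that is nonzero at a given vertex shows that $\rho^2\le5/4$. The support of $\zeta$ misses every $A_i$ and contains no rigid set.

Let $\mathcal F'$ consist of those $f\in\mathcal F$ for which each $\chi_if$ is orthogonal to the first eigenfunction of $P_i$. Then $\dim\mathcal F'\ge k-r$. For $f\in\mathcal F'$, put
$$Q_i=\sum_{e=xy}c_e\chi_i(x)\chi_i(y)(\nabla_ef)^2+W(\chi_if).$$
Then $\sum_iQ_i\le\frac54Q(f)$. Rigidity and (10) give
$$2M_i\|\chi_if\|^2\le Q(\chi_if)\le Q_i+M_i\|\chi_if\|^2.$$
Since $M_i\ge20\tau$ and $Q(f)\le\tau\|f\|^2$, it follows that
$$\sum_iQ(\chi_if)\le\tfrac52Q(f),\qquad\|\rho f\|\le\tfrac14\|f\|,\qquad\|\zeta f\|\ge\tfrac12\|f\|.\tag{11}$$

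Define a new potential by $W'_x=W_x+\sum_yc_{xy}(\zeta_x-\zeta_y)^2$. From $(\chi_x-\chi_y)f_x=\nabla_e(\chi f)-\chi_y\nabla_ef$ we get
$$(\zeta_x-\zeta_y)^2f_x^2\le4\sum_i(\chi_i(x)-\chi_i(y))^2f_x^2\le8\sum_i(\nabla_e(\chi_if))^2+10(\nabla_ef)^2.$$
So (11) gives $W'(f)\le W(f)+60Q(f)$ on $\mathcal F'$. Therefore
$$T^2\mathcal E(f)+W'(f)\le244\,\tau\|\zeta f\|^2\qquad(f\in\mathcal F').$$

Apply Lemma 2 to $\mathcal F'$, with potential $W'$ and vertex weights $m\zeta^2$. Every function $g$ satisfies $Q(\zeta g)\le2\mathcal E(g)+2W'(g)$. Multiplying the functions from Lemma 2 by $\zeta$ thus gives at least $c_0(k-r)$ disjoint subsets of $\operatorname{supp}\zeta$ with $\lambda_1\le s_0$.

If $P\subset\operatorname{supp}\zeta$ and $\lambda_1(P)\le s_j$ with $j<b$, then $\lambda_2(P)<4s_j$, because $P$ is not rigid. By Lemma 3, $P$ contains two disjoint sets with $\lambda_1\le s_{j+1}$.

After $b$ rounds we have at least $k-r$ disjoint subsets of $\operatorname{supp}\zeta$ with $\lambda_1\le s_b\le C\tau$. Together with $A_1,\dots,A_r$, they prove the proposition. ∎

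## 5. Proof of Theorem B

It remains to prove (1) for $1<p<2$. We use Morse theory to replace a set of genus $k$ by a $k$-dimensional linear space. The link between Morse indices of $p$-eigenfunctions and weighted linear Laplacians is studied in [DSP].

The Hessian of $\|u\|_p^p$ is singular where $u$ vanishes. We therefore first replace this norm by a functional whose Hessian is controlled by a regular weight $U$.

### 5.1. A regularized norm

Fix $\lambda>\lambda_{k,p}$. Choose $0<\varepsilon\le\delta$ such that
$$\mu(V)\delta^p\le\tfrac12,\qquad d_x\varepsilon^p\le\lambda\mu_x\delta^p\quad\text{for all }x.$$
Put
$$\varphi(t)=\frac{(t^2+\varepsilon^2)^{p/2}-\varepsilon^p}{p},\qquad a(t)=(t^2+\varepsilon^2)^{(p-2)/2}.$$
Then
$$\varphi'(t)=ta(t),\qquad\varphi''\ge(p-1)a,\qquad\varphi(t)\le|t|^p/p,\qquad\varphi(t)\le t\varphi'(t)\le2\varphi(t).$$

Define $N(u)$ as the minimum over $U\in(0,\infty)^V$ of
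$$\frac12\sum_x\mu_xU_x^{p-2}(u_x^2+\delta^2)+\frac{2-p}2\Big[\frac1{4p}\sum_x\mu_xU_x^p+\frac1{12\lambda}\sum_{e=xy}w_e\varphi(U_x-U_y)\Big].$$
This expression has positive definite Hessian in $U$. It tends to infinity when some $U_x$ tends to $0$ or $\infty$. So the minimizer $U=U(u)$ is unique and smooth in $u$, and $N$ is smooth and even. The minimizer satisfies
$$\sum_yw_{xy}\varphi'(U_x-U_y)=3\lambda\mu_xU_x^{p-3}\big(4u_x^2+4\delta^2-U_x^2\big).\tag{12}$$
At a vertex where $U$ is smallest, the left side is nonpositive. Hence $U\ge2\delta$.

Write $B(f,f')=\sum_x\mu_xU_x^{p-2}f_xf'_x$. Keeping $U$ fixed gives a quadratic upper bound for $N$ that is exact at $u$. Thus
$$N'(u)=B(u,\cdot),\qquad N''(u)\le B.\tag{13}$$
We also have
$$\frac{\|u\|_p^p}{2p}\le N(u)\le B(u,u)+\frac12.\tag{14}$$

For the lower bound, drop $\delta$ and the edge terms. The infimum at the vertex $x$ then occurs at $U_x=2|u_x|$ and equals $2^{p-2}\mu_x|u_x|^p/p$.

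For the upper bound, multiply (12) by $U_x$ and sum. This shows that the square bracket is at most $S=\sum\mu U^{p-2}(u^2+\delta^2)$. Hence $N(u)\le S\le B(u,u)+\frac12$.

By (13) and (14), $\mathcal M=\{N=1\}$ is a smooth compact symmetric hypersurface that meets each ray from the origin once.

### 5.2. A critical point of large index

Let $I(u)=\sum_ew_e\varphi(\nabla_eu)$. Take a set of genus at least $k$ on which $R_p<\lambda$, and project it radially to $\mathcal M$. The image $K$ has genus at least $k$. By (14), $I<2\lambda$ on $K$.

**Claim.** $I|_{\mathcal M}$ has a critical point $u$ with $I(u)\le2\lambda$ whose Hessian is nonpositive on a $(k-1)$-dimensional tangent subspace $\mathcal F_0$.

This is a standard index estimate. Approximate $I$ in $C^2$ by Morse functions $I_n$ on $\mathcal M/\pm\cong\mathbb{RP}^{|V|-1}$. For large $n$, choose a regular value $c_n$ between $\max_KI_n$ and $2\lambda$.

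Suppose all critical points in $\{I_n\le c_n\}$ have index at most $k-2$. Then this set has the homotopy type of a CW complex of dimension at most $k-2$ [Mil, §3]. By cellular approximation, its inclusion is homotopic to a map into $\mathbb{RP}^{k-2}$. Lifting the homotopy gives an odd map $K\to S^{k-2}$, which is impossible.

So $I_n$ has a critical point of index at least $k-1$ below the level $2\lambda$. A subsequential limit of these points and of $(k-1)$-dimensional negative subspaces proves the claim.

Fix this $u$ and $U=U(u)$. Put
$$A(f,f')=\sum_ew_e\,a(\nabla_eu)\,\nabla_ef\,\nabla_ef'.$$
The Lagrange equation is $A(u,\cdot)=\lambda'B(u,\cdot)$, that is,
$$\sum_yw_{xy}\varphi'(u_x-\sigma_{xy}u_y)=\lambda'\mu_xU_x^{p-2}u_x.\tag{15}$$
Since $A(u,u)\le2I(u)\le4\lambda$ and $B(u,u)\ge\frac12$, we have $0\le\lambda'\le8\lambda$.

On $\mathcal F_0$ we have $(p-1)A\le I''(u)\le\lambda'N''(u)\le\lambda'B$. Tangent vectors are orthogonal to $u$ for $B$, and hence also for $A$. So
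$$A(f,f)\le\frac{8\lambda}{p-1}B(f,f)\quad\text{on the $k$-dimensional space }\mathcal F=\mathcal F_0\oplus\mathbb Ru.\tag{16}$$

Finally, we show that $|u|\le U$. Suppose that $|u|-U$ has a positive maximum at $x$, and by symmetry let $u_x>0$. Then $u_x-\sigma_{xy}u_y\ge U_x-U_y$ for every neighbour $y$. Comparing (15) with (12) gives
$$8\lambda U_x^{p-2}u_x\ge9\lambda U_x^{p-3}u_x^2,$$
which contradicts $u_x>U_x$.

### 5.3. A Hardy inequality

Orient each edge $e=xy$ so that $U_x\ge U_y$. Omitting the subscript $e$, put
$$t=U_x-U_y,\qquad\ell=\sqrt{\max(t,|\nabla u|)^2+\varepsilon^2},\qquad\kappa=\ell/U_x,\qquad\gamma=w\ell^{p-2}.$$
Since $|u|\le U$, we have $0<\kappa\le3$. For $s=t$ and for $s=\nabla u$,
$$\gamma\le w\,a(s),\qquad w|\varphi'(s)|\le\gamma\ell.\tag{17}$$

We will apply Proposition 1 with
$$\|g\|^2=\sum_x\mu_xU_x^pg_x^2,\qquad\mathcal E(g)=\sum_ew\kappa^{p-2}U_y^p(\nabla g)^2,$$
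and with a multiple of the potential
$$W_0(g)=\sum_ew\kappa^p\big(U_x^pg_x^2+U_y^pg_y^2\big).$$

**Lemma 5.** For every $g$, with $f=Ug$,
$$\mathcal E(g)+W_0(g)\le CZ,\qquad\text{where }Z=\sum_e\gamma(\nabla f)^2+\lambda\|g\|^2.$$

*Proof.* On each edge put $z=f_y^2/(U_xU_y)$. Define
$$X=\sum_e\gamma\ell^2z,\qquad X_1=\sum_e\gamma t^2z,\qquad X_2=\sum_e\gamma(\nabla u)^2g_x^2,\qquad Y=\sum_e\gamma\kappa|f_x^2-f_y^2|.$$
We first show that $X\le CZ$.

We have $|f_x^2-f_y^2|\le2|f_y||\nabla f|+(\nabla f)^2$ and $\kappa^2f_y^2\le\ell^2z$. So Cauchy–Schwarz gives
$$Y\le2\sqrt{XZ}+3Z.\tag{18}$$

Multiply (12) by $f_x^2/U_x$ and sum over $x$. The right side is at least $-3\lambda\|g\|^2$. On each edge,
$$\frac{f_x^2}{U_x}-\frac{f_y^2}{U_y}=\frac{f_x^2-f_y^2}{U_x}-tz.$$
With (17), this gives
$$X_1\le3Z+Y.\tag{19}$$

Next, (15) and $|u|\le U$ give $A(u,ug^2)\le8\lambda\|g\|^2$. On each edge,
$$\nabla(ug^2)=g_x^2\nabla u+\sigma u_y(g_x^2-g_y^2),\qquad U_y|g_x^2-g_y^2|\le\frac{|f_x^2-f_y^2|}{U_x}+2tz.$$
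With (17) and Cauchy–Schwarz, this gives
$$X_2\le8Z+Y+2\sqrt{XX_1}.\tag{20}$$

If $U_y\le U_x/2$, then $\ell\le6t$. Otherwise $z\le4g_x^2+4(\nabla f)^2/U_x^2$, and so
$$\ell^2z\le t^2z+4(\nabla u)^2g_x^2+16(\nabla f)^2+\varepsilon^2z.$$
By the choice of $\varepsilon$, we have $\sum_e\gamma\varepsilon^2z\le\sum_yd_y\varepsilon^pg_y^2\le\lambda\|g\|^2$. Hence
$$X\le36X_1+4X_2+16Z.\tag{21}$$
If $X\ge Z$, then (18) and (19) give $Y,X_1\le8\sqrt{XZ}$. Then (20) and (21) give $X\le CX^{3/4}Z^{1/4}$. So $X\le CZ$ in all cases.

It remains to bound each edge term. Since $\nabla g=\nabla f/U_x-\sigma tf_y/(U_xU_y)$,
$$w\kappa^{p-2}U_y^p(\nabla g)^2\le\gamma U_xU_y(\nabla g)^2\le2\gamma(\nabla f)^2+2\gamma\ell^2z.$$
The two potential terms satisfy
$$w\kappa^pU_x^pg_x^2=\gamma\kappa^2f_x^2\le2\gamma\ell^2z+18\gamma(\nabla f)^2,\qquad w\kappa^pU_y^pg_y^2\le\gamma\ell^2z.$$
Summing over the edges proves the lemma. ∎

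### 5.4. Conclusion

For $f=Ug$ we have $B(f,f)=\|g\|^2$ and $\sum\gamma(\nabla f)^2\le A(f,f)$. By (16) and Lemma 5,
$$\mathcal E(g)+W_0(g)\le\frac{C\lambda}{p-1}\|g\|^2$$
on a $k$-dimensional space. Apply Proposition 1 with $W=T^2W_0$. It gives nonzero disjointly supported functions $g_1,\dots,g_k$ with
$$\mathcal E(g_i)+T^2W_0(g_i)\le\frac{CT^2\lambda}{p-1}\|g_i\|^2.$$

For each such $g$, put $v=Ug^{\langle2/p\rangle}$. It has the same support as $g$, and $\|v\|_p^p=\|g\|^2$. On an edge, let $\Gamma=\max(|g_x|,|g_y|)$. We have $\nabla v=t\,g_x^{\langle2/p\rangle}+U_y\nabla g^{\langle2/p\rangle}$, so (4) gives
$$|\nabla v|^p\le C\big(\kappa^pU_x^pg_x^2+U_y^p\,\Gamma^{2-p}|\nabla g|^p\big).$$
By the weighted arithmetic–geometric mean inequality,
$$\Gamma^{2-p}|\nabla g|^p\le(T\kappa)^p\Gamma^2+(T\kappa)^{p-2}(\nabla g)^2.$$
Therefore
$$\mathcal E_p(v)\le CT^{p-2}\big(\mathcal E(g)+T^2W_0(g)\big)\le\frac{CT^p\lambda}{p-1}\|v\|_p^p.$$
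Letting $\lambda\downarrow\lambda_{k,p}$ proves (1). Inequality (2) follows from (5). ∎

## 6. Proof of Theorem C

Fix $k\ge500$. Write $\operatorname{Ent}F=\mathbb EF\log F-\mathbb EF\,\log\mathbb EF$. The main step is the following construction.

**Proposition 6.** There is a finite unsigned graph, with $\mu$ a probability measure, that has two properties.

1. There is an odd continuous map $\theta\mapsto f_\theta$ from $S^{k-1}$ to $\mathbb R^V\setminus\{0\}$ with $R_1(f_\theta)\le C$.
2. Every $f:V\to[1,k]$ satisfies $\operatorname{Ent}_\mu f\le\mathcal E_1(f)$.

The vertices will be randomized sign patterns of a Gaussian field on the sphere. The field has many well separated scales, so that near each point it behaves like a random walk along one branch of a tree.

### 6.1. The Gaussian field

For $0<r<1$, choose a finite $r/2$-dense set $Z(r)\subset S^{k-1}$. For $z\in Z(r)$ put
$$\beta^r_z(\theta)=(r-|\theta-z|)_+-(r-|\theta+z|)_+ .$$
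The map $\beta^r:S^{k-1}\to\mathbb R^{Z(r)}$ is odd, continuous and nowhere zero. Its $z$-coordinate vanishes unless $z$ is within distance $r$ of $\pm\theta$.

Choose an integer $J\ge1$ with $2Je^{-J/2}\le\frac12k^{-2}$. Radii $r_1,\dots,r_J$ are chosen below. Put $\phi_j=\beta^{r_j}/|\beta^{r_j}|$ and $H=\bigoplus_{j=1}^J\mathbb R^{Z(r_j)}$. Define
$$\Phi_j(\theta)=J^{-1/2}\big(\phi_1(\theta),\dots,\phi_j(\theta),0,\dots,0\big)\in H,\qquad\Phi_0=0,\qquad\Phi=\Phi_J.$$
A *segment at $\theta$* is a vector $\Phi_b(\theta)-\Phi_a(\theta)$ with $0\le a\le b\le J$.

Let $g$ be a standard Gaussian vector in $H$. Put
$$M_j(\theta)=\langle g,\Phi_j(\theta)\rangle,\qquad M_j^*(\theta)=\max_{i\le j}|M_i(\theta)|.$$
For each $\theta$, the sequence $M_j(\theta)$ is a Gaussian random walk with step variance $1/J$. In particular, $\mathbb P(M_J^*(\theta)\ge s)\le2e^{-s^2/2}$.

Call $\theta$ *regular* (for $g$) if, for every $1\le j\le J$:

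- $|M_j(\theta)-M_{j-1}(\theta)|\le1$;
- $\lfloor M_{j-1}^*(z)\rfloor=\lfloor M_{j-1}^*(\theta)\rfloor$ whenever $|z-\theta|\le r_j$.

We choose the radii so that
$$\mathbb P(\theta\text{ is not regular})\le k^{-2}\qquad\text{for every }\theta.\tag{22}$$
By the choice of $J$, the first condition fails for some $j$ with probability at most $\frac12k^{-2}$. The second condition is trivial for $j=1$, so take $r_1=1/2$.

Given $r_1,\dots,r_{j-1}$ with $j\ge2$, the random function $M^*_{j-1}$ is uniformly continuous. The law of $M_{j-1}^*(\theta)$ has no atoms and does not depend on $\theta$. So for small enough $r_j$, the second condition fails at level $j$ with probability at most $k^{-2}/(2J)$, uniformly in $\theta$. This gives (22).

Finally, let $c_*=\mathbb E|\tanh\xi|$ for a standard normal $\xi$. Choose $0<r<1$ so that $|\Phi(z)-\Phi(\theta)|\le c_*/2$ whenever $|z-\theta|\le r$. Put
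$$\mathcal N=Z(r),\qquad X=\big(\langle g,\Phi(\theta)\rangle\big)_{\theta\in\mathcal N}\in\mathbb R^{\mathcal N}.$$

### 6.2. The key inequality

**Lemma 7.** There are functions $s_\theta(g)\ge0$, for $\theta\in\mathcal N$, with $\mathbb Es_\theta\le C$ and the following property. For every smooth $F:\mathbb R^{\mathcal N}\to[1,k]$ with bounded derivatives,
$$\Big|\sum_{\theta\in\mathcal N}\mathbb E[\partial_\theta F(X)]\,\Phi(\theta)\Big|^2\le\mathbb EF(X)\cdot\sum_{\theta\in\mathcal N}\mathbb E\big[s_\theta\,|\partial_\theta F(X)|\big].$$

*Proof.* Give the coordinate $(j,z)$ of $H$ the random label $\lfloor M^*_{j-1}(z)\rfloor$. This label depends only on the coordinates of $g$ at levels below $j$. Let $\Pi_n$ be the projection onto the coordinates with label $n$, for $n=0,1,2,\dots$.

Because labels depend only on earlier levels, every fixed $\Psi\in H$ satisfies
$$\mathbb E\langle\Pi_ng,\Psi\rangle^2=\mathbb E|\Pi_n\Psi|^2\le\min\{1,2e^{-n^2/2}\}\,|\Psi|^2.\tag{23}$$
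For the same reason, Gaussian integration by parts in each coordinate gives
$$u_n:=\mathbb E[F\,\Pi_ng]=\sum_\theta\mathbb E[\partial_\theta F\;\Pi_n\Phi(\theta)].\tag{24}$$
Here and below, $F$ and its derivatives are evaluated at $X$. The vector to be estimated is $u=\sum_nu_n=\mathbb E[Fg]$. Note that $|u|\le k$.

Suppose $\theta$ is regular. Since $M^*_{j-1}$ is even, every level-$j$ coordinate in the support of $\Phi(\theta)$ has label $\lfloor M^*_{j-1}(\theta)\rfloor$. The levels at which this label equals $n$ form an interval $(a,b]$. So $\Pi_n\Phi(\theta)$ is a segment at $\theta$, and it is zero if $n>M_J^*(\theta)$.

If the interval is nonempty, then $|M_i(\theta)|\le n+2$ for $a\le i\le b$. Hence $|\langle\Pi_ng,\Psi\rangle|\le2n+4$ for every segment $\Psi$ at a regular $\theta$.

Now fix a deterministic segment $\Psi$ at any $\theta$. Bound the contribution of the irregular event by Cauchy–Schwarz, using (22) and (23). Since $1\le F\le k$,
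$$|\langle u_n,\Psi\rangle|\le(2n+4)\,\mathbb EF+k\cdot k^{-1}\le(2n+5)\,\mathbb EF.\tag{25}$$

The vector $u_n$ is deterministic. So (25) also holds pointwise for $\Psi=\Pi_n\Phi(\theta)$ whenever $\theta$ is regular. Taking the inner product of (24) with $u_n$ gives
$$|u_n|^2\le(2n+5)\,\mathbb EF\cdot A_n+|u_n|B_n,$$
where
$$A_n=\sum_\theta\mathbb E\big[|\partial_\theta F|\,1_{\{M_J^*(\theta)\ge n\}}\big],\qquad B_n=\sum_\theta\mathbb E\big[|\partial_\theta F|\,1_{\{\theta\text{ irregular}\}}|\Pi_n\Phi(\theta)|\big].$$
Thus $|u_n|\le\sqrt{(2n+5)\,\mathbb EF\cdot A_n}+B_n$. Summing over $n$ and using Cauchy–Schwarz, we get $|u|\le\alpha+\sum_nB_n$, where
$$\alpha^2=C\,\mathbb EF\cdot\sum_n(n+1)^3A_n.$$
It follows that
$$|u|^2\le\alpha^2+2|u|\sum_nB_n\le\alpha^2+2k\,\mathbb EF\cdot\sum_nB_n.$$
This is the required inequality, with
$$s_\theta=C(1+M_J^*(\theta))^4+2k\,1_{\{\theta\text{ irregular}\}}\sum_n|\Pi_n\Phi(\theta)|.$$
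By (22), (23) and Cauchy–Schwarz, $\mathbb Es_\theta\le C$. ∎

### 6.3. Proof of Proposition 6

**An entropy inequality.** Let $g'$ be an independent copy of $g$, with corresponding vector $X'$. For $F$ as in Lemma 7, put $P_tF(x)=\mathbb EF(x+\sqrt t\,X)$. Differentiating $\mathbb E\,(P_tF\log P_tF)(\sqrt{1-t}\,X')$ in $t$ gives the standard heat semigroup identity
$$\operatorname{Ent}F(X)=\frac12\int_0^1\mathbb E\left[\frac{|\sum_\theta(\partial_\theta P_tF)\,\Phi(\theta)|^2}{P_tF}\big(\sqrt{1-t}\,X'\big)\right]dt.$$
Apply Lemma 7 to the function $y\mapsto F(x+\sqrt t\,y)$. It shows that the fraction, evaluated at $x$, is at most
$$t^{-1/2}\sum_\theta\mathbb E\big[s_\theta(g)\,|\partial_\theta F(x+\sqrt t\,X)|\big].$$

Now let $t$ be random, independent of $g$ and $g'$, with probability density $1/(2\sqrt t)$ on $(0,1)$. Put $Y=\sqrt{1-t}\,X'+\sqrt t\,X$. Then $Y$ has the law of $X$, and
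$$\operatorname{Ent}F(Y)\le\sum_\theta\mathbb E\big[s_\theta(g)\,|\partial_\theta F(Y)|\big].\tag{26}$$

**The graph.** Given $(g,g',t)$, choose independent signs $\omega_\theta$ with means $\tanh Y_\theta$. Let $V=\{\pm1\}^{\mathcal N}$, and let $\mu$ be the law of $\omega$. It has full support.

Write $v^\theta$ for $v\in V$ with coordinate $\theta$ flipped. Give the edge $\{v,v^\theta\}$ the weight $\mathbb E[(1+s_\theta)1_{\{\omega\in\{v,v^\theta\}\}}]$. Then
$$\mathcal E_1(f)=\sum_\theta\mathbb E\big[(1+s_\theta)\,|f(\omega)-f(\omega^\theta)|\big].$$

**Property 2.** Let $f:V\to[1,k]$, and write $\mathbb E[f(\omega)\mid g,g',t]=F(Y)$. The function $F$ is multilinear in the variables $\tanh Y_\theta$, so
$$|\partial_\theta F(Y)|\le\mathbb E\big[\,|f(\omega)-f(\omega^\theta)|\ \big|\ g,g',t\big].$$
We decompose the entropy as
$$\operatorname{Ent}_\mu f=\operatorname{Ent}F(Y)+\mathbb E\operatorname{Ent}(f(\omega)\mid Y).$$
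By (26), the first term is at most $\sum_\theta\mathbb E[s_\theta|f(\omega)-f(\omega^\theta)|]$.

Entropy is convex and homogeneous, so $\operatorname{Ent}(a+b1_A)\le b\operatorname{Ent}1_A\le b$ for $a,b\ge0$. On a two-point space, the entropy of a positive function is therefore at most its oscillation. By tensorization of entropy, the second term is at most $\sum_\theta\mathbb E|f(\omega)-f(\omega^\theta)|$. Adding the two bounds proves Property 2.

**Property 1.** For $\theta\in S^{k-1}$, put
$$\alpha_z(\theta)=\frac{\beta^r_z(\theta)}{\sum_{z'}|\beta^r_{z'}(\theta)|},\qquad f_\theta(v)=\sum_{z\in\mathcal N}\alpha_z(\theta)\,v_z.$$
This family is odd and continuous in $\theta$. Each coordinate function $v_z$ has energy $2\,\mathbb E(1+s_z)\le C$. So $\mathcal E_1(f_\theta)\le C$.

If $\alpha_z(\theta)\ne0$, then $\tilde z=\operatorname{sgn}(\alpha_z(\theta))\,z$ is within distance $r$ of $\theta$. By Jensen's inequality and the choice of $r$,
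$$\|f_\theta\|_1\ge\mathbb E\Big|\sum_z|\alpha_z(\theta)|\tanh\langle g,\Phi(\tilde z)\rangle\Big|\ge\mathbb E\big|\tanh\langle g,\Phi(\theta)\rangle\big|-\frac{c_*}2=\frac{c_*}2.$$
This proves Property 1. ∎

### 6.4. The examples

**The case $p=1$.** Take the graph of Proposition 6. By Property 1 and the Borsuk–Ulam theorem, $\lambda_{k,1}\le C$.

Let $\mu(A)=\alpha\le2/k$, and apply Property 2 to $f=1+(k-1)1_A$. This gives
$$(k-1)\,\mathcal E_1(1_A)\ge k\alpha\log k-(1+k\alpha)\log(1+k\alpha)\ge k\alpha(\log k-3).$$
Thus
$$\lambda_{k,1}\le C,\qquad\mathcal E_1(1_A)\ge\tfrac12\log k\cdot\mu(A)\quad\text{whenever }\mu(A)\le2/k.\tag{27}$$

**The case $p>1$.** We use the noisy cube, as in [LOT]. Let $\mu$ be uniform on $\{\pm1\}^{k\times m}$. Let $x$ be a uniform point, and obtain $x'$ by flipping each coordinate independently with probability $\eta=1/\log k$. For $v\ne v'$, put $w_{vv'}=\mathbb P(x=v,\,x'=v')$. Then $d\le\mu$.

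Hypercontractivity [OD, Chapter 9] gives $\mathbb P(x\in A,\,x'\in A)\le\mu(A)^{1/(1-\eta)}$.

Consider the functions $f=\sum_ia_im^{-1/2}\sum_jx_{ij}$ with $a\in S^{k-1}$. Let $N_i$ be the number of flips in row $i$. Khintchine's inequality gives
$$\|f\|_p\ge c,\qquad\mathcal E_p(f)\le C_p\,\mathbb E\big(\max_iN_i/m\big)^{p/2}.$$
The last expectation tends to $\eta^{p/2}$ as $m\to\infty$. So for large $m$,
$$\lambda_{k,p}^{1/p}\le\frac{C_p}{\sqrt{\log k}},\qquad\mathcal E_1(1_A)\ge c\,\mu(A)\quad\text{whenever }\mu(A)\le2/k.\tag{28}$$

**Making the examples normalized and bipartite.** Choose $\varepsilon>0$ with $2\varepsilon d\le\mu$. For the noisy cube, take $\varepsilon=1/2$. Define a graph on $V\times\{0,1\}$ as follows.

- For each ordered adjacent pair $x,y$, join $(x,0)$ to $(y,1)$ with weight $\varepsilon w_{xy}$.
- For each $x$, join $(x,0)$ to $(x,1)$ with weight $\mu_x-\varepsilon d_x$, which is at least $\varepsilon d_x$.

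This graph is bipartite, and $(x,i)$ has degree $\mu_x$. Use these degrees as vertex weights. Copying a function to both layers multiplies $R_p$ by $\varepsilon$. So the new $\lambda_{k,p}$ is at most $\varepsilon$ times the old one.

If a set has layers $A_0$ and $A_1$, the triangle inequality shows that its boundary weight is at least $\varepsilon\big(\mathcal E_1(1_{A_0})+\mathcal E_1(1_{A_1})\big)$. Among any $k$ disjoint sets, one has $\mu(A_0)+\mu(A_1)\le2/k$.

Hence (27) gives $h_k\ge\frac\varepsilon2\log k$ and $\lambda_{k,1}\le C\varepsilon$. Likewise, (28) gives $h_k\ge c$ and $\lambda_{k,p}^{1/p}\le C_p/\sqrt{\log k}$.

This proves Theorem C for $\sigma\equiv1$. Changing the sign of functions on one layer gives the same values of $h_k$ and $\lambda_{k,p}$ for $\sigma\equiv-1$. ∎
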